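\documentclass[reqno,12pt]{amsart}
\usepackage{amssymb,amsmath,a4wide}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\ee}{\mathbb E}
\newcommand{\pp}{\mathbb P}
\newcommand{\eps}{\varepsilon}
\newcommand{\DD}{\mathcal D}
\newcommand{\EE}{\mathcal E}
\newcommand{\FF}{\mathcal F}

\begin{document}

\title[Vlasov--Poisson dynamics for point charges]
{Concentration estimates and Landau damping for point charges in three dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider $N$ point charges in the three-dimensional torus, moving under the exact Coulomb force, with neither cut-off nor noise. We prove that their empirical measure concentrates around the solution of the nonlinear Vlasov--Poisson system in two regimes. The first consists of perturbations of a Maxwellian with amplitude up to $N^{-2/15-\eta}$, far above the thermal level $N^{-1/2}$. There we identify the law of the whole system in total variation, and deduce nonlinear Landau damping for the particles over polynomially long times. The second consists of plane waves of arbitrary amplitude with a very large transverse temperature, for either sign of the force. The main tool is an explicit approximate solution of the Liouville equation.
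\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

A plasma or a galaxy is made of finitely many particles, yet it is usually described by a kinetic equation for a continuous density. To justify this, one would like to bound the probability that the empirical measure $\hat\mu^N_t$ of the particles departs from the solution of that equation. For interacting diffusions, Bolley, Guillin and Villani~\cite{BGV} obtained bounds of the form
\begin{equation}\label{bgv}
\pp\Bigl[\sup_{0\le t\le T}W_1(\hat\mu^N_t,\mu_t)>u\Bigr]\le C(1+Tu^{-2})\,e^{-cNu^2}
\end{equation}
for $N$ larger than a negative power of $u$, where $W_1$ is the Wasserstein distance. They first treat independent variables, and then transfer the estimate by a coupling which requires a Lipschitz interaction force.

The force of physical interest is the three-dimensional Coulomb force, and the dynamics is Newtonian. In that setting even the convergence of $\hat\mu^N_t$ to the solution of the Vlasov--Poisson system is an open problem. The available results modify the force, add noise, or assume a single velocity at each point.

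Lipschitz forces were treated in~\cite{BH,Dob}. Singularities $|x|^{-\alpha}$ were reached by Hauray and Jabin~\cite{HJ} for $\alpha<1$, then by Grass~\cite{Gr}, and by Bresch, Duerinckx and Jabin~\cite{BDJ} for $\alpha<3/2$. Duerinckx and Jabin~\cite{DJ} recently settled the two-dimensional Coulomb case. Nam and Nguyen~\cite{NN} went beyond square-integrable forces in three dimensions, without reaching the Coulomb exponent $\alpha=2$. For that exponent, the limit is known with a cut-off at distance $N^{-1/3+\eta}$~\cite{LP} or $N^{-5/12+\eta}$~\cite{FP}, with noise in the velocities~\cite{BJS,FW,JiW}, and for monokinetic data~\cite{Ser}. Work near equilibrium concerns smooth or sub-Coulomb potentials; see for instance~\cite{BHJ,CR,DSR}. In particular, the nonlinear Landau damping of Mouhot and Villani~\cite{MV} is a theorem about the kinetic equation, and to our knowledge it has not been established for point charges.

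In this paper we keep the exact force and the deterministic dynamics. Our main result concerns a Vlasov--Poisson solution $f_t$ at distance $\eps$ from a Maxwellian. We exhibit a probability measure $G_t$ on the $N$-particle phase space, comparable to $f_t^{\otimes N}$, such that
\[
\bigl\|\,\text{law of the system at time $t$}-G_t\bigr\|_{TV}\le C_\eta\,(1+t)\,\eps\,N^{2/15+\eta}.
\]
When the right-hand side is small, concentration estimates for independent variables pass to the particles, and observables follow $f_t$ with accuracy $\sqrt{\log N/N}$. Since $\eps$ may be much larger than $N^{-1/4}$, this resolves the nonlinear terms of the equation. The same construction also yields dynamics of large amplitude, for plane waves in a plasma which is very hot in the transverse directions.

In both cases the solution $f_t$ depends on $N$. We do not prove the mean-field limit for a fixed non-equilibrium solution, and that problem remains open.

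The results are stated in the next section. Two exponential moment bounds are proved in the Appendix.

\section{Tools and main results}

\subsection{The particle system and its limit}

Let $\T^3=\R^3/\mathbb Z^3$, and write $|y|$ for the distance to the origin in $\T^3$. Let $g$ be the solution of $-\Delta g=\delta_0-1$ with zero mean, and let $K=-\nabla g$. The particles $z_i=(x_i,v_i)\in\T^3\times\R^3$ obey
\begin{equation}\label{newton}
\dot x_i=v_i,\qquad \dot v_i=F_i:=\frac1{N-1}\sum_{j\ne i}K(x_i-x_j),\qquad i=1,\dots,N.
\end{equation}
We set $Z=(z_1,\dots,z_N)$ and $\hat\mu^N_t=N^{-1}\sum_i\delta_{z_i(t)}$. By conservation of energy, \eqref{newton} defines a global flow $\Phi_t$ on configurations with distinct positions. This flow preserves Lebesgue measure. The Vlasov--Poisson system is
\begin{equation}\label{vp}
\partial_tf+v\cdot\nabla_xf+E\cdot\nabla_vf=0,\qquad E=K*\rho,\qquad\rho=\int f\,dv .
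\end{equation}
By a solution we always mean a positive $C^2$ solution of unit mass. We write $f=Me^h$, where $M$ is the standard Gaussian density in $v$, and we measure $h$ by
\[
\|h\|:=\sup_{x,v}\ \frac{|h|+|\nabla_{x,v}h|+|\nabla^2_{x,v}h|}{1+|v|}.
\]

\subsection{Modulated Gibbs measures}

For a kernel $a(z,z')$, let $\Pi_ta$ be its centering in both variables:
\[
\Pi_ta(z,z')=a(z,z')-\int a(\zeta,z')f_t(d\zeta)-\int a(z,\zeta)f_t(d\zeta)+\iint a\,df_t\,df_t .
\]
We use the \textbf{pair statistic}
\[
S_t[a]=\frac1{N-1}\sum_{i\ne j}\Pi_ta(z_i,z_j).
\]
The \textbf{modulated energy} and the \textbf{modulated Gibbs measure} are
\[
\EE_t=\tfrac12S_t[g(x-x')],\qquad G_t=\mathcal Z_t^{-1}e^{-\EE_t}f_t^{\otimes N},
\]
where $\mathcal Z_t$ is a normalizing constant. For $f=M$ this is the usual Gibbs measure. These objects come from~\cite{Ser,BJW,RS}, and were used for kinetic systems with noise in~\cite{FW}.

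By Lemma~\ref{energy}, the density of $G_t$ with respect to $f_t^{\otimes N}$ is bounded in every $L^q$ with $q<\infty$, uniformly in $N$, as long as $\rho_t$ is bounded. Thus events which are very unlikely for independent particles are also very unlikely under $G_t$.

\subsection{Perturbations of equilibrium}

\begin{theorem}\label{main}
For every $\eta>0$ there is a constant $C$ with the following property. Let $f=Me^h$ solve \eqref{vp} on $[0,T]$, with $\sup_t\|h_t\|\le\eps\le1$. Let $N\ge2$ and
\[
\delta:=(1+T)\,\eps\,N^{2/15+\eta}.
\]
If $Z(0)$ has law $G_0$, then the solution of \eqref{newton} satisfies
\[
\sup_{0\le t\le T}\bigl\|\operatorname{Law}(Z(t))-G_t\bigr\|_{TV}\le C\delta .
\]
\end{theorem}

The counterpart of \eqref{bgv} is the following.

\begin{theorem}\label{conc}
Under the same assumptions, there are $c,C>0$, depending only on $\eta$, such that for every $1$-Lipschitz function $\varphi$ and every $u>0$, the probabilities
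\[
\pp\Bigl[\sup_{t\le T}\Bigl|\int\varphi\,d(\hat\mu^N_t-f_t)\Bigr|>u\Bigr]
\quad\text{and}\quad
\pp\Bigl[\sup_{t\le T}W_1(\hat\mu^N_t,f_t)>CN^{-1/6}+u\Bigr]
\]
are both at most
\[
C\bigl(\delta+N^{-1}\bigr)+C\bigl((1+T)N\bigr)^{21}e^{-cNu^2}.
\]
Moreover, if a sequence of events has probability tending to $0$ when $Z(0)$ has law $G_0$, the same holds when the initial particles are independent with law $f_0$.
\end{theorem}

\subsection{Landau damping}

Fix a real trigonometric polynomial $p(x)$ with zero mean.

\begin{corollary}\label{landau}
Let $\beta\ge0$ and $\alpha>2/15+3\beta$. Let the initial particles be independent with law $f_0=M(1+\eps p)$, where $\eps=N^{-\alpha}$. For each $k\in\mathbb Z^3\setminus\{0\}$ there are $c,C>0$ such that, with probability tending to $1$, for all $t\in[0,N^\beta]$,
\[
\Bigl|\frac1N\sum_{j=1}^Ne^{-2i\pi k\cdot x_j(t)}-\widehat{\rho_t}(k)\Bigr|\le C\sqrt{\frac{\log N}N},
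\qquad\text{where}\quad|\widehat{\rho_t}(k)|\le C\eps e^{-ct}.
\]
Here $\rho_t$ is the density of the solution of the nonlinear system \eqref{vp}.
\end{corollary}

So each mode of the particle density decays exponentially to the level of thermal fluctuations, up to a logarithm, and then stays there.

\begin{remark}
For $\alpha<1/4$ the error is much smaller than $\eps^2$, the size of the quadratic terms in \eqref{vp}. For instance, if $p=\cos(2\pi e_1\cdot x)$, then $\partial_t^2\rho$ at $t=0$ contains the harmonic $-\eps^2\cos(4\pi e_1\cdot x)$, which the linearized equation does not produce.
\end{remark}

\subsection{Plane waves of large amplitude}

Write $x=(x^\parallel,x^\perp)\in\T\times\T^2$ and $v=(v^\parallel,v^\perp)\in\R\times\R^2$. In this subsection $K$ may be replaced by $-K$, which covers gravitation. If $f^\flat$ solves the one-dimensional Vlasov--Poisson system with the same sign, then for every $U>0$
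\begin{equation}\label{plane}
f_t(x,v)=f^\flat_t(x^\parallel,v^\parallel)\,\frac{e^{-|v^\perp|^2/2U^2}}{2\pi U^2}
\end{equation}
solves \eqref{vp}. Let $\hat\mu^{N,\flat}_t$ be the image of $\hat\mu^N_t$ under $(x,v)\mapsto(x^\parallel,v^\parallel)$.

\begin{theorem}\label{waves}
Fix $T,\eta>0$ and a one-dimensional solution $f^\flat=Me^h$ with $\sup_{t\le T}\|h_t\|<\infty$. Let $N^{1/3+\eta}\le U\le N$, and let the initial particles be independent with the law $f_0$ given by \eqref{plane}. Then there is a constant $C$ such that, with probability tending to $1$, the solution of \eqref{newton} exists on $[0,T]$ and
\[
\sup_{t\le T}W_1\bigl(\hat\mu^{N,\flat}_t,f^\flat_t\bigr)\le C\,\frac{\log N}{\sqrt N}.
\]
\end{theorem}

No smallness or stability is assumed here. The theorem applies, for example, to the two-stream instability in its fully nonlinear stage.

\subsection{Strategy and plan}

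We do not compare particles with mean-field trajectories. We look instead for a density which almost solves the Liouville equation in $L^1$. The error can then be estimated at a fixed time, under a measure for which the particles are independent.

The density $G_t$ is not good enough. Its logarithmic derivative along the flow is essentially the pair statistic $S[K\cdot\nabla_vh]$, which is dominated by the closest pair and is typically of size $\eps N^{1/3}$. However, this quantity oscillates quickly in time. We subtract the derivative of a small corrector, and so replace $K$ by its average along free trajectories of duration $\tau$. The averaged term has size $\eps\tau^{-1/2}$. The deviation from free motion costs $\eps N^{2/3}\tau^2$, because the fluctuating force on a particle is of order $N^{-1/3}$. The choice $\tau=N^{-4/15}$ gives the exponent $2/15$.

Correctors of this kind are classical in averaging problems~\cite{PSV}, and ours is a truncation of the first term of Bogoliubov's expansion. The gain from integrating the force in time is also used in~\cite{HJ,Gr,FP} and, through kinetic regularization, in~\cite{DJ}. The new point is that for the exact Coulomb force the corrected density has a small error in $L^1$.

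Section~\ref{sec:indep} contains the estimates at fixed time. They are propagated along the flow in Section~\ref{sec:liouville}. Section~\ref{sec:pde} gives the bounds on $h$ needed for Landau damping, and Section~\ref{sec:concl} deduces the concentration estimates.

\subsection{Remarks and further developments}

We do not expect $2/15$ to be optimal. Heuristically, collisions produce a total relative entropy of order $\eps^2T\log N$. This suggests that Theorem~\ref{main} should persist almost up to $\eps=(\log N)^{-1/2}$ on bounded time intervals, and fail at fixed amplitude. A proof of the general mean-field limit would then need a weaker notion of approximation, or a corrector with a much longer memory.

Theorem~\ref{main} uses repulsion, since $e^{-\EE_t}$ is not integrable for gravitation. The anisotropy in Theorem~\ref{waves} is extreme. Its role is to make close encounters so brief that they no longer contribute to the entropy.

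\section{The case of independent variables}\label{sec:indep}

\subsection{Notation}

In this section $f$ solves \eqref{vp} with either sign of $K$. We set
\[
D=\partial_t+v\cdot\nabla_x+E\cdot\nabla_v,\qquad
\DD=\partial_t+\sum_i\bigl(v_i\cdot\nabla_{x_i}+F_i\cdot\nabla_{v_i}\bigr).
\]
Thus $\DD$ is the derivative along \eqref{newton}. Let $1\le U\le N$ and $0<\eps\le1$, and put
\[
m(v)=1+|v^\parallel|+\frac{|v^\perp|}U,\qquad
\gamma(v)=U^{-2}\exp\Bigl(-\frac{|v^\parallel|^2}4-\frac{|v^\perp|^2}{4U^2}\Bigr).
\]
Let $\psi(t,x,v)$ be a $C^1$ vector field whose derivatives grow at most polynomially. We assume
\begin{equation}\label{H}
\begin{gathered}
f\le C_0\gamma,\qquad |E|+|\partial_{x^\parallel}E|+U|\nabla_{x^\perp}E|\le C_0\eps,\\
|\psi|+|\nabla_v\psi|+|D\psi|\le C_0\,\eps\,m .
\end{gathered}
\end{equation}
We write $A\lesssim B$ for $A\le C(\log N)^CB$, where $C$ depends only on $C_0$.

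The time $t$ is fixed and usually omitted. The symbol $\ee$ denotes expectation under $f_t^{\otimes N}$, and $\|a\|_q$ is the norm of a kernel in $L^q(f_t\otimes f_t)$. We set $y=x-x'$ and $w=v-v'$. For a vector field $b(y,w)$, the expression $b\cdot\psi$ stands for the kernel $b(y,w)\cdot\psi(z)$.

The terms of $S[a]$ belonging to different unordered pairs are orthogonal. Hence
\begin{equation}\label{L1L2}
\ee|S[a]|\le4N\|a\|_1,\qquad \ee\,S[a]^2\le4\|a\|_2^2 .
\end{equation}

Let $\mathcal L=D+v'\cdot\nabla_{x'}+E(x')\cdot\nabla_{v'}$. Since $f$ solves \eqref{vp}, integration by parts shows that $\mathcal L$ commutes with $\Pi$. Therefore
\begin{equation}\label{DS}
\DD S[a]=S[\mathcal La]+\sum_i\bigl(F_i-E(x_i)\bigr)\cdot\nabla_{v_i}S[a].
\end{equation}
Also, $D\log f=0$ and $\int\nabla_vf\,dv=0$, so
\begin{equation}\label{Dlog}
\DD\log f^{\otimes N}=\sum_i\bigl(F_i-E(x_i)\bigr)\cdot\nabla_v\log f(z_i)=S[K\cdot\nabla_v\log f].
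\end{equation}

\subsection{Averages along free trajectories}

Let $r=N^{-2}$, and let $K_r$ be the convolution of $K$ with a standard mollifier at scale $r$. This regularization enters only the corrector, not the dynamics. We have
\[
|K_r|\le C(|y|+r)^{-2},\qquad|\nabla K_r|\le C(|y|+r)^{-3},\qquad\|K-K_r\|_{L^1(\T^3)}\lesssim r.
\]
For $0<\tau\le1$, define
\[
\bar K(y,w)=\frac1\tau\int_0^\tau K_r(y-sw)\,ds,\qquad
J(y,w)=\int_0^\tau\Bigl(1-\frac s\tau\Bigr)K_r(y-sw)\,ds .
\]
An integration by parts in $s$ gives
\begin{equation}\label{cell}
w\cdot\nabla_yJ=K_r-\bar K .
\end{equation}
Moreover $|J|+\tau|\bar K|\le C\kappa_0$ and $|\nabla_wJ|\le C\kappa_1$, where
\[
\kappa_j(y,w)=\int_0^\tau\frac{s^j\,ds}{(|y-sw|+r)^{2+j}},\qquad j=0,1.
\]
For $b\ge0$ put
\[
I[b]=\sup_v\iint b(y,v-v')\,m(v')^4\gamma(v')\,dy\,dv',
\qquad\text{and let}\quad\omega=\frac\tau U+\tau^2 .
\]

\begin{lemma}\label{kernels}
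We have
\[
I[\kappa_0]\lesssim\tau,\qquad I[\kappa_1]\lesssim\tau^2,\qquad I[\kappa_0^2]\lesssim\omega,\qquad
I\bigl[\,|y|^{-2}(\kappa_0+\kappa_1)\bigr]\lesssim\omega/\tau .
\]
\end{lemma}

\begin{proof}
The first two bounds follow by integrating in $y$. For the others, we separate the regions near $0$ and near $\xi$ to get
\begin{equation}\label{conv}
\int_{\T^3}\frac{dy}{|y|^2\,(|y-\xi|+r)^{1+j}}\lesssim\frac1{(|\xi|+r)^{j}},\qquad j=1,2 .
\end{equation}
Under the finite measure $m(v')^4\gamma(v')\,dv'$, the point $sw^\perp\in\T^2$ has a density bounded by $B=C(1+(Us)^{-2})$, uniformly in $v$. Against such a density, $|\xi^\perp|^{-1}$ has integral $O(\sqrt B)$, and $(|\xi^\perp|+r)^{-2}$ has integral $O(B\log N)$. Together with the trivial bound $r^{-j}$, this gives
\begin{equation}\label{vel}
\int\frac{m(v')^4\gamma(v')\,dv'}{(|sw|+r)^j}\lesssim1+\frac1{(Us+r)^j},\qquad j=1,2 .
\end{equation}
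Expand $\kappa_0^2$ as a double integral in time, and apply \eqref{conv} and \eqref{vel} to the difference of the two times. We obtain
\[
I[\kappa_0^2]\lesssim\tau\int_0^\tau\Bigl(1+\frac1{Us+r}\Bigr)ds\lesssim\omega .
\]
In the same way, for $j=0,1$,
\[
I\bigl[|y|^{-2}\kappa_j\bigr]\lesssim\int_0^\tau s^j\Bigl(1+\frac1{(Us+r)^{j+1}}\Bigr)ds\lesssim\tau+\frac1U .\qedhere
\]
\end{proof}

\subsection{The corrector}

Set $A=S[K\cdot\psi]$ and $V=S[J\cdot\psi]$, and define the remainder $R$ by
\begin{equation}\label{decomp}
A=\DD V+S[\bar K\cdot\psi]+R .
\end{equation}

\begin{proposition}\label{corrector}
Under \eqref{H},
\begin{align}
(\ee V^2)^{1/2}&\lesssim\eps\sqrt\omega,\label{V2}\\
\ee|R|&\lesssim\eps\Bigl(N^{2/3}\tau^2+N^{1/6}\sqrt\omega+\frac\omega\tau+\eps N\tau^3\Bigr),\label{R1}\\
\ee|VA|&\lesssim\eps^2\Bigl(N^{1/3}\sqrt\omega+\frac\omega\tau\Bigr).\label{VA}
\end{align}
\end{proposition}

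\begin{proof}
Estimate \eqref{V2} follows from \eqref{L1L2} and Lemma~\ref{kernels}. By \eqref{DS} and \eqref{cell}, $R=R_1-R_2-R_3-R_4$, where
\begin{align*}
R_1&=S[(K-K_r)\cdot\psi],&
R_2&=S[J\cdot D\psi],\\
R_3&=S\bigl[\bigl((E(x)-E(x'))\cdot\nabla_wJ\bigr)\cdot\psi\bigr],&
R_4&=\sum_i(F_i-E(x_i))\cdot\nabla_{v_i}V .
\end{align*}

\textbf{Step 1: Terms involving two particles.}
By \eqref{L1L2}, we have $\ee|R_1|\lesssim\eps/N\le\eps\omega/\tau$ and $\ee|R_2|\lesssim\eps\sqrt\omega$. For $R_3$, inserting the point $x-sw$ and using \eqref{H} gives
\[
|E(x)-E(x')|\le C\eps\bigl(|y-sw|+s\,m(w)\bigr).
\]
Use this inside the integral defining $\nabla_wJ$. The kernel of $R_3$ is then a sum of two kernels, bounded by $C\eps^2\tau\,m(v)\kappa_0$ and by $C\eps^2\tau\,m(v)m(w)\kappa_1$. We apply the $L^2$ bound in \eqref{L1L2} to the first and the $L^1$ bound to the second. Since $m(w)\le m(v)+m(v')$, this gives
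\[
\ee|R_3|\lesssim\eps^2\bigl(\tau\sqrt\omega+N\tau^3\bigr).
\]

\textbf{Step 2: The fluctuating force.}
Condition on $z_1$, and write $\ee'$ for the conditional expectation. For a function $a$ of one particle, let $|a|_q$ be its norm in $L^q(f)$, and set
\[
\langle a\rangle=\frac1{N-1}\sum_{j\ge2}\Bigl(a(z_j)-\int a\,df\Bigr).
\]
Then $\ee'|\langle a\rangle|\le2|a|_1$ and $\ee'|\langle a\rangle|^2\le|a|_2^2/(N-1)$. We also have
\begin{equation}\label{product}
\ee'\bigl[|\langle a\rangle|\,|\langle b\rangle|\bigr]\le2|a|_1\,\ee'|\langle b\rangle|
+\frac{\bigl||a||b|\bigr|_1+|a|_1|b|_1}{N-1}.
\end{equation}
Indeed, bound $|\langle a\rangle|$ by $|a|_1$ plus the average of the $|a(z_j)|$, and separate the $j$-th term from $\langle b\rangle$. The rest of $\langle b\rangle$ is independent of $z_j$, and its first absolute moment is at most $\ee'|\langle b\rangle|$ by Jensen's inequality.

Now $F_1-E(x_1)=\langle a\rangle$ with $a(z')=K(x_1-x')$. Split $a=a_0+a_1$, where $a_1$ is the part on $|y|\le N^{-1/3}$. Then $|a_0|_2\lesssim N^{1/6}$ and $|a_1|_1\lesssim N^{-1/3}$, so
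\[
\ee'|\langle a\rangle|\lesssim N^{-1/3}.
\]

When $V$ is differentiated in $v_1$, the centering terms which do not depend on $z_1$ disappear. The remaining ones center the derivative in the other variable. Therefore $\nabla_{v_1}V=\langle b_0\rangle+\langle b_1\rangle$, where $b_0$ comes from differentiating $\psi$ and $b_1$ from differentiating $J$. They satisfy
\[
|b_0|\le C\eps\,m(v_1)\,\kappa_0,\qquad|b_1|\le C\eps\,m(v_1)m(v')\,\kappa_1 .
\]
Apply \eqref{product} to the pairs $(b_1,a)$ and $(a_1,b_0)$, and the Cauchy--Schwarz inequality to $(a_0,b_0)$. By Lemma~\ref{kernels},
\[
\ee'\bigl[|F_1-E(x_1)|\,|\nabla_{v_1}V|\bigr]
\lesssim\eps\,m(v_1)\Bigl(N^{-1/3}\tau^2+N^{-5/6}\sqrt\omega+\frac{\omega}{N\tau}\Bigr).
\]
Integrating in $z_1$ and multiplying by $N$ bounds $\ee|R_4|$. This proves \eqref{R1}.

\textbf{Step 3: The product $VA$.}
Split $K=K'+K''$, where $K''$ is the part on $|y|\le\ell:=N^{-2/3}$. We have $\|K'\cdot\psi\|_2\lesssim\eps N^{1/3}$. By Cauchy--Schwarz, $K'$ therefore contributes $\lesssim\eps^2N^{1/3}\sqrt\omega$. The contribution of $K''$ is at most
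\[
N\,\ee\bigl[\,|\Pi(K''\cdot\psi)(z_1,z_2)|\,|V|\,\bigr],\qquad\text{with}\quad
|\Pi(K''\cdot\psi)|\lesssim\eps\,m(v)\bigl(|y|^{-2}\mathbf 1_{|y|\le\ell}+\ell\bigr).
\]
Condition on $z_1$ and $z_2$. The terms of $V$ containing at most one of these two particles have conditional $L^2$ norm $\lesssim\eps\sqrt\omega\,m(v_1)m(v_2)$, by orthogonality and Lemma~\ref{kernels}. The two terms containing both are $\lesssim\eps N^{-1}m(v_1)m(v_2)(\kappa_0+\tau)$. Integrating in $z_1,z_2$ and using the last bound of Lemma~\ref{kernels}, we get a contribution $\lesssim\eps^2(N\ell\sqrt\omega+\omega/\tau)$. This proves \eqref{VA}.
\end{proof}

\section{The Liouville equation}\label{sec:liouville}

\subsection{Proof of Theorem~\ref{main}}\label{sec:near}

We may assume $\eps\le N^{-2/15}$, since otherwise $\delta\ge1$. Take $U=1$ and $\psi=\nabla_vh$. The bound on $h$ gives $f\le C\gamma$ and $\|\rho-1\|_{C^1}\le C\eps$, hence $\|E\|_{C^1}\le C\eps$. Equation \eqref{vp} reads $Dh=E\cdot v$, so $D\psi=E-\nabla_xh$. Thus \eqref{H} holds with a numerical constant $C_0$.

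\textbf{Step 1: Cancellation of the Maxwellian part.}
Formula \eqref{DS} applies to the kernel $g(x-x')$ away from collisions, since $g\in W^{1,1}$. As $K$ is odd, it gives
\[
\DD\EE=-\tfrac12S[K(y)\cdot w]=-S[K\cdot v].
\]
Let $\widehat G_t=e^{-\EE_t}f_t^{\otimes N}$. By \eqref{Dlog},
\[
\DD\log\widehat G=S[K\cdot(\nabla_v\log f+v)]=A .
\]

\textbf{Step 2: An approximate solution.}
Choose $\tau=N^{-4/15}$, so that $\omega\le2\tau$. Set
\[
\widetilde G=\widehat G\,\chi(V),\qquad\chi=1-\tanh .
\]
By \eqref{decomp},
\[
\DD\widetilde G=\widehat G\,\Bigl((\chi+\chi')(V)\,A-\chi'(V)\bigl(S[\bar K\cdot\psi]+R\bigr)\Bigr).
\]
Since $|\chi'|\le1$ and $|(\chi+\chi')(V)|\le2|V|$, we have
\[
|\DD\widetilde G|\le2\,\widehat G\,X,\qquad X:=|VA|+|S[\bar K\cdot\psi]|+|R| .
\]
Lemma~\ref{kernels} and \eqref{L1L2} give $\ee|S[\bar K\cdot\psi]|\lesssim\eps\tau^{-1/2}$. Combining this with Proposition~\ref{corrector},
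\[
\ee X\lesssim\eps\bigl(N^{2/15}+N^{1/30}+1+\eps N^{1/5}\bigr)\lesssim\eps N^{2/15}.
\]

It remains to insert the weight $e^{-\EE}$. The function $X$ is bounded by a sum of $O(N^4)$ terms. Each is at most $\eps N^C$, times a polynomial in the velocities, times at most one factor $|x_i-x_j|^{-2}$. Hence the $L^{5/4}$ norm of $X$ is at most $\eps N^{C}$. Interpolating with the $L^1$ bound, we find $q>1$, depending only on $\eta$, such that
\[
(\ee X^q)^{1/q}\le C_\eta\,\eps N^{2/15+\eta}.
\]
H\"older's inequality and Lemma~\ref{energy} now give
\begin{equation}\label{residual}
\|\DD\widetilde G_t\|_{L^1}\le C_\eta\,\eps N^{2/15+\eta}.
\end{equation}
Likewise, \eqref{V2} gives
\begin{equation}\label{close}
\|\widetilde G_t-\widehat G_t\|_{L^1}\le\ee\bigl[e^{-\EE}|V|\bigr]\le C\eps .
\end{equation}

\textbf{Step 3: Propagation.}
Let $\Delta=\sup_{t\le T}|\widetilde G_t\circ\Phi_t-\widehat G_0|$. The flow preserves Lebesgue measure, so \eqref{residual} and \eqref{close} yield
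\begin{equation}\label{Delta}
\int\Delta\,dZ\le\|\widetilde G_0-\widehat G_0\|_{L^1}+\int_0^T\|\DD\widetilde G_t\|_{L^1}\,dt\le C\delta .
\end{equation}
Using \eqref{close} again, we get $\|\widehat G_0\circ\Phi_{-t}-\widehat G_t\|_{L^1}\le C\delta$. By Jensen's inequality, $\mathcal Z_0\ge e^{-\ee\EE_0}=1$. Normalizing the two densities therefore multiplies this bound by at most $2$, and Theorem~\ref{main} is proved.

We record one more consequence of \eqref{Delta}. Let $\Omega_0=\{\Delta\le\widehat G_0/2\}$. On this set, $\widehat G_0\le2\widetilde G_t\circ\Phi_t\le4\widehat G_t\circ\Phi_t$ for all $t\le T$. Hence
\begin{equation}\label{dom1}
G_0(\Omega_0^c)\le C\delta,\qquad
\pp\bigl[Z(0)\in\Omega_0,\ Z(t)\in dZ\bigr]\le4e^{-\EE_t}f_t^{\otimes N}(dZ)\quad(t\le T).
\end{equation}

\subsection{Plane waves}

\begin{proposition}\label{dom2}
In the setting of Theorem~\ref{waves}, there is a constant $C_T$ with the following property. For every $B\ge1$ and all large $N$, there is an event $\Omega_0$ of probability at least $1-C_T/B$ on which the solution exists up to time $T$, and
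\[
\pp\bigl[\Omega_0,\ Z(t)\in dZ\bigr]\le e^Bf_t^{\otimes N}(dZ)\qquad(t\le T).
\]
\end{proposition}

\begin{proof}
Take $\psi=\nabla_v\log f$. Then $D\psi=-\nabla_x\log f$, and \eqref{H} holds with $\eps=1$ and with $C_0$ independent of $N$. Choose $\tau=N^{-1/3-\eta/2}$. Then $\tau U\ge N^{\eta/2}$ and $\omega\le2\tau^2$. Consequently the three quantities in Proposition~\ref{corrector} tend to $0$, uniformly in $t\le T$.

\textbf{Step 1: The averaged force.}
Write $\bar K=\bar K^\flat+\bar K^\perp$, where $\bar K^\flat$ is the mean of $\bar K$ in $y^\perp$. The mean of $K$ in $y^\perp$ is the one-dimensional Coulomb kernel, which is bounded by $1/2$. So $|\bar K^\flat|\le1/2$. By Lemma~\ref{bounded}, the statistic $Y=S[\bar K^\flat\cdot\psi]$ satisfies
\begin{equation}\label{expY}
\ee\,e^{\lambda|Y|}\le C
\end{equation}
for some $\lambda>0$ independent of $N$ and $t$.

For the other part, bound $f$ by $C_0\gamma$ and use Parseval's identity in $y$. We have $|\widehat{K_r}(k)|\le C|k|^{-1}(1+r|k|)^{-1}$. Averaging in time multiplies this coefficient by a factor of modulus at most $\min(1,|\tau k\cdot w|^{-1})$. Under the measure $m(v)^2\gamma(v)\gamma(v')\,dv\,dv'$, the variable $k\cdot w$ has density at most $C/(U|k^\perp|)$. Hence
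\[
\|\bar K^\perp\cdot\psi\|_2^2\le\frac C{\tau U}\sum_{k^\perp\ne0}\frac1{|k|^2\,|k^\perp|\,(1+r|k|)^2}\lesssim\frac1{\tau U}\longrightarrow0 .
\]
Thus \eqref{decomp} becomes
\begin{equation}\label{decomp2}
A=\DD V+Y+R',\qquad\sup_{t\le T}\ee|R'|\to0 .
\end{equation}

\textbf{Step 2: Stopping.}
Along a trajectory, \eqref{Dlog} gives
\[
L(t):=\log\frac{f_0^{\otimes N}(Z(0))}{f_t^{\otimes N}(Z(t))}=-\int_0^tA\,ds .
\]
Let $\sigma$ be the first time in $[0,T]$ at which $|L|\ge B$, or $|V|\ge1$, or two particles are within distance $r$. Set $\sigma=\infty$ if there is no such time. For either sign of the force, the solution exists up to $\sigma\wedge T$.

Write $\mathbf E$ for expectation over the initial data. By Liouville's theorem, for every function $\phi\ge0$,
\begin{equation}\label{change}
\mathbf E\bigl[\mathbf 1_{\sigma>t}\,e^{-L(t)}\phi(Z(t))\bigr]\le\ee\,\phi,
\qquad\text{and so}\qquad
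\mathbf E\bigl[\mathbf 1_{\sigma>t}\,\phi(Z(t))\bigr]\le e^B\,\ee\,\phi .
\end{equation}
In particular, for a $C^1$ function $\Xi(t,Z)\ge0$,
\[
\mathbf E\sup_{t\le\sigma\wedge T}\Xi(t,Z(t))\le\mathbf E\,\Xi(0,Z(0))+e^B\int_0^T\ee|\DD\Xi|\,dt .
\]

Apply this first to $\Xi=\sum_{i<j}\vartheta(|x_i-x_j|/r)$, where $\vartheta\ge0$ is smooth, equals $1$ on $[0,1]$ and vanishes beyond $2$. The right-hand side is $O(N^2r^3+e^BTN^2r^2U)$, which tends to $0$.

Next take $\Xi=V^2/(1+V^2)$. By \eqref{decomp2},
\[
|\DD\Xi|\le2\bigl(|VA|+|VY|+|R'|\bigr).
\]
The right-hand side again tends to $0$, by Proposition~\ref{corrector} and \eqref{expY}. So, for fixed $B$, the probability of stopping for the second or third reason tends to $0$.

\textbf{Step 3: The entropy estimate.}
We follow the relative entropy argument of~\cite{JW}. Let
\[
\Lambda(t)=\mathbf E\sup_{s\le t\wedge\sigma}|L(s)|.
\]
The inequality $\lambda|Y|\le L+e^{\lambda|Y|-L}$, together with \eqref{change} and \eqref{expY}, gives
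\[
\lambda\,\mathbf E\bigl[\mathbf 1_{\sigma>t}|Y|\bigr]\le\Lambda(t)+C .
\]
Integrating \eqref{decomp2} up to $t\wedge\sigma$, we get
\[
\Lambda(t)\le2+\frac1\lambda\int_0^t(\Lambda(s)+C)\,ds+e^BT\sup_{s\le T}\ee|R'| .
\]
For large $N$ the last term is at most $1$. Gronwall's lemma then bounds $\Lambda(T)$ by a constant independent of $B$. By Markov's inequality, the probability of stopping for the first reason is at most $\Lambda(T)/B$. It remains to take $\Omega_0=\{\sigma=\infty\}$ and use \eqref{change}.
\end{proof}

\section{PDE estimates}\label{sec:pde}

We use the following case of the theorem of Mouhot and Villani~\cite[Theorem~2.6]{MV}. For $f_0=M(1+\eps p)$ as in Corollary~\ref{landau}, with $\eps$ small enough, the repulsive system \eqref{vp} has a global smooth solution, and
\begin{equation}\label{damping}
\|\rho_t-1\|_{C^2}\le C\eps e^{-ct}.
\end{equation}
The constants depend only on $p$. The same bound holds for $\|E_t\|_{C^2}$.

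\begin{proposition}\label{hbound}
This solution satisfies $\|h_t\|\le C\eps(1+t)^2$.
\end{proposition}

\begin{proof}
In the variables $\xi=x-tv$ and $v$, the characteristics solve
\[
\dot\xi=-tE(t,\xi+tv),\qquad\dot v=E(t,\xi+tv).
\]
This vector field has $C^2$ norm at most $C\eps(1+t)^3e^{-ct}$, which is integrable in time. Hence the backward flow $(\xi,v)\mapsto(\xi_0,v_0)$ differs from the identity by $O(\eps)$ in $C^2$, uniformly in $t$. Since $f$ is constant along characteristics,
\[
h(t,x,v)=\log\bigl(1+\eps p(\xi_0)\bigr)+\tfrac12(v-v_0)\cdot(v+v_0).
\]
As a function of $(\xi,v)$, this expression and its first two derivatives are $O(\eps(1+|v|))$. Returning to the variables $(x,v)$ costs a factor $C(1+t)^2$.
\end{proof}

\section{Conclusion}\label{sec:concl}

\subsection{Concentration estimates}

We pass from fixed times to a time interval by a discretization, as in~\cite{BGV}. Let $\FF$ be a family of $1$-Lipschitz functions. They are functions of $(x,v)$ in the setting of Theorem~\ref{conc}, and of $(x^\parallel,v^\parallel)$ in the setting of Theorem~\ref{waves}. Put
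\[
d_t(Z)=\sup_{\varphi\in\FF}\Bigl|\frac1N\sum_i\varphi(z_i)-\int\varphi\,df_t\Bigr|,\qquad
b_N=\sup_{t\le T}\int d_t\,df_t^{\otimes N}.
\]

\begin{lemma}\label{transfer}
Let $\Omega_0$ be an event. Assume that for every $t\le T$, the law of $Z(t)$ restricted to $\Omega_0$ has a density with respect to $f_t^{\otimes N}$ whose $L^8$ norm is at most $Q$. Then, for all $u>0$,
\[
\pp\Bigl[\Omega_0,\ \sup_{t\le T}d_t(Z(t))>b_N+u\Bigr]\le CQ\Bigl(\frac1N+\bigl((1+T)N\bigr)^{21}e^{-cNu^2}\Bigr),
\]
where $c$ and $C$ depend only on $C_0$.
\end{lemma}

\begin{proof}
Since $\pp[\Omega_0]\le Q$, we may assume that $u\ge N^{-1/2}$ and that $N$ is large.

In the variables under consideration, $f_t$ has a square-exponential moment bounded in terms of $C_0$. It therefore satisfies a $T_1$ transportation inequality, and its tensor powers have Gaussian concentration for the $\ell^1$ distance~\cite{DGW}. The function $d_t$ is $N^{-1}$-Lipschitz for that distance, so
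\[
f_t^{\otimes N}\bigl[d_t>b_N+u/2\bigr]\le e^{-cNu^2}.
\]
By H\"older's inequality, after decreasing $c$,
\begin{equation}\label{fixed}
\pp\bigl[\Omega_0,\ d_t(Z(t))>b_N+u/2\bigr]\le Qe^{-cNu^2}.
\end{equation}

Let $\Gamma=N^{-1}\sum_i(|v_i|+|F_i|)$, with $v_i^\parallel$ in place of $v_i$ for plane waves. Since $K\in L^{9/7}$, the function $\Gamma$ is bounded in $L^{9/7}(f_t^{\otimes N})$. H\"older's inequality shows that $\mathbf 1_{\Omega_0}\Gamma(Z(t))^{9/8}$ has expectation at most $CQ$. Hence, on $\Omega_0$ and outside an event of probability $CQ/N$,
\[
\int_0^T\Gamma(Z(t))^{9/8}\,dt\le(1+T)N .
\]
For $0\le t-s\le((1+T)N)^{-20}$, it follows that
\[
|d_t(Z(t))-d_s(Z(s))|\le\int_s^t\Gamma+C(t-s)\le N^{-4/3}+C(t-s)\le u/2 .
\]
It remains to sum \eqref{fixed} over a grid of this mesh.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{conc}]
We may assume $\delta\le1$. By \eqref{dom1} and Lemma~\ref{energy}, Lemma~\ref{transfer} applies with a numerical constant $Q$. If $\FF=\{\varphi\}$, then $b_N\le CN^{-1/2}$, and this term is absorbed by changing the constants. If $\FF$ contains all $1$-Lipschitz functions, then $d_t=W_1(\hat\mu^N_t,f_t)$, and $b_N\le CN^{-1/6}$ by~\cite[Theorem~1]{FG} in dimension $6$. This proves both estimates.

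For the last assertion, $g\in L^2$ and \eqref{L1L2} give $\ee\,\EE_0^2\le C$. Also $\mathcal Z_0\le C$ by Lemma~\ref{energy}. For every event $\Omega$ and every $s>0$, we therefore have
\[
f_0^{\otimes N}(\Omega)\le Ce^{s}G_0(\Omega)+Cs^{-2}.
\]
Let $N\to\infty$, and then $s\to\infty$.
\end{proof}

\subsection{Landau damping}

By Proposition~\ref{hbound}, Theorem~\ref{conc} applies on $[0,N^\beta]$ with
\[
\delta\le CN^{3\beta-\alpha+2/15+\eta}.
\]
This tends to $0$ if $\eta$ is small enough. Take for $\varphi$ the real and imaginary parts of $e^{-2i\pi k\cdot x}/(2\pi|k|)$, and take $u=C\sqrt{\log N/N}$ with $C$ large. The last assertion of Theorem~\ref{conc} transfers the estimate to independent initial data. Together with \eqref{damping}, this proves Corollary~\ref{landau}.

\subsection{Plane waves}

Apply Lemma~\ref{transfer} to the event of Proposition~\ref{dom2}, with $Q=e^B$ and with all $1$-Lipschitz functions of $(x^\parallel,v^\parallel)$. In dimension $2$, \cite[Theorem~1]{FG} gives $b_N\le CN^{-1/2}\log N$. Take $u=N^{-1/2}\log N$. The probability that the conclusion of Theorem~\ref{waves} fails is then at most $C_T/B+o(1)$. Since $B$ is arbitrary, the theorem follows.

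\appendix

\section{Exponential moments of pair statistics}

Uniform bounds on partition functions, due to Wang and Zhao, play a similar role in~\cite{FW}. We give a short proof of the version we need.

\begin{lemma}\label{energy}
If $\rho\le C_0$, then $\ee\,e^{-q\EE}\le C(q,C_0)$ for all $q\ge1$ and $N\ge2$.
\end{lemma}

\begin{proof}
We use the inequality of Gin\'e, Lata\l a and Zinn~\cite[Section~3]{GLZ}. For a bounded symmetric kernel $b$ with $\Pi b=b$, the probability that $|\sum_{i\ne j}b(z_i,z_j)|\ge u$ is at most
\[
C\exp\Bigl(-c\min\Bigl\{\frac{u^2}{N^2\|b\|_2^2},\ \frac u{N\|b\|_{\rm op}},\
\Bigl(\frac u{\sqrt N\,b_*}\Bigr)^{2/3},\ \Bigl(\frac u{\|b\|_\infty}\Bigr)^{1/2}\Bigr\}\Bigr).
\]
Here $c,C$ are numerical, $\|b\|_{\rm op}$ is the operator norm on $L^2(f)$, and $b_*=\sup_z\|b(z,\cdot)\|_{L^2(f)}$.

Let $\lambda\ge1$ be chosen below. As $\EE\ge-CN$, we may assume $N\ge\lambda^6$. Write $g=\int_0^\infty(p_s-1)\,ds$, where $p_s$ is the heat kernel of $\T^3$. Up to an additive constant, which does not affect $S$, we have $g=g_1+g_2+g_3$ with
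\[
g_1=\int_0^{\lambda^2/N}p_s\,ds,\qquad g_2=\int_{\lambda^2/N}^{\lambda^{-2}}p_s\,ds,\qquad
g_3=\int_{\lambda^{-2}}^\infty(p_s-1)\,ds .
\]
Since $g_1\ge0$ has integral $\lambda^2/N$, we have $S[g_1]\ge-C\lambda^2$. If a bounded kernel $a$ is positive definite, so is $\Pi a$, and hence $S[a]\ge-8\|a\|_\infty$. This gives
\[
S[g_3]\ge-C\lambda,\qquad S[g_2]\ge-C\sqrt N/\lambda .
\]
For $b=\Pi g_2/(N-1)$ we have
\[
\|b\|_2+b_*\le\frac CN,\qquad\|b\|_{\rm op}\le\frac C{N\lambda^2},\qquad\|b\|_\infty\le\frac C{\lambda\sqrt N}.
\]
For $u\le C\sqrt N/\lambda$, the inequality above therefore bounds the probability of $\{S[g_2]\le-u\}$ by $Ce^{-c\min(u^2,\lambda u)}$, with $c$ independent of $\lambda$. For larger $u$ this event is empty. It remains to choose $\lambda$ with $c\lambda\ge q$ and to integrate the tail.
\end{proof}

The next estimate is of the type introduced by Jabin and Wang~\cite{JW}.

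\begin{lemma}\label{bounded}
If $f\le C_0\gamma$ and $|a(z,z')|\le C_0\,m(v)$, then $\ee\,e^{\lambda|S[a]|}\le C$, for some $\lambda,C>0$ depending only on $C_0$.
\end{lemma}

\begin{proof}
We have $|\Pi a|\le Cm(v)$, and the variables $m_i=m(v_i)$ are independent and uniformly sub-Gaussian. It suffices to show that $\|S[a]\|_{L^q}\le Cq$ for all $q\ge2$.

The randomization inequality for centered $U$-statistics~\cite[Theorem~3.5.3]{dlPG} allows us to multiply the term $(i,j)$ by $\epsilon_i\epsilon_j$, for independent random signs $\epsilon_i$, at the cost of a numerical factor in $L^q$. The $L^q$ norm of a Rademacher chaos of order two is at most $q$ times its $L^2$ norm. Hence
\[
\|S[a]\|_{L^q}\le Cq\,\Bigl\|\Bigl(\frac1N\sum_im_i^2\Bigr)^{1/2}\Bigr\|_{L^q}\le Cq\bigl(1+\sqrt{q/N}\bigr).
\]
This is enough for $q\le N$. For $q\ge N$, we use $|S[a]|\le C\sum_im_i$, whose $L^q$ norm is at most $C(N+\sqrt{Nq})\le Cq$.
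\end{proof}

\begin{thebibliography}{99}

\bibitem{BHJ} J. Barr\'e, M. Hauray and P.-E. Jabin. Stability of trajectories for $N$-particle dynamics with a singular potential. \emph{J. Stat. Mech.} (2010), P07005.

\bibitem{BGV} F. Bolley, A. Guillin and C. Villani. Quantitative concentration inequalities for empirical measures on non-compact spaces. \emph{Probab. Theory Related Fields} 137 (2007).

\bibitem{BH} W. Braun and K. Hepp. The Vlasov dynamics and its fluctuations in the $1/N$ limit of interacting classical particles. \emph{Comm. Math. Phys.} 56 (1977).

\bibitem{BDJ} D. Bresch, M. Duerinckx and P.-E. Jabin. A duality method for mean-field limits with singular interactions. arXiv:2402.04695.

\bibitem{BJS} D. Bresch, P.-E. Jabin and J. Soler. A new approach to the mean-field limit of Vlasov--Fokker--Planck equations. \emph{Anal. PDE} 18 (2025).

\bibitem{BJW} D. Bresch, P.-E. Jabin and Z. Wang. Mean field limit and quantitative estimates with singular attractive kernels. \emph{Duke Math. J.} 172 (2023).

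\bibitem{CR} E. Caglioti and F. Rousset. Long time estimates in the mean field limit. \emph{Comm. Math. Phys.} 277 (2008).

\bibitem{dlPG} V. de la Pe\~na and E. Gin\'e. \emph{Decoupling: From Dependence to Independence}. Springer, 1999.

\bibitem{DGW} H. Djellout, A. Guillin and L. Wu. Transportation cost-information inequalities and applications to random dynamical systems and diffusions. \emph{Ann. Probab.} 32 (2004).

\bibitem{Dob} R. L. Dobrushin. Vlasov equations. \emph{Funct. Anal. Appl.} 13 (1979).

\bibitem{DJ} M. Duerinckx and P.-E. Jabin. A duality method for mean-field limits with singular interactions: the 2D Vlasov--Poisson equation and fluctuations. arXiv:2608.04104.

\bibitem{DSR} M. Duerinckx and L. Saint-Raymond. Lenard--Balescu correction to mean-field theory. \emph{Probab. Math. Phys.} 2 (2021).

\bibitem{FP} M. Feistl-Held and P. Pickl. On the mean-field limit for the Vlasov--Poisson system. arXiv:2504.01471.

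\bibitem{FW} X. Feng and Z. Wang. Modulated Gibbs measure and mean-field limit for 3D Vlasov--Poisson--Fokker--Planck equations. arXiv:2609.08640.

\bibitem{FG} N. Fournier and A. Guillin. On the rate of convergence in Wasserstein distance of the empirical measure. \emph{Probab. Theory Related Fields} 162 (2015).

\bibitem{GLZ} E. Gin\'e, R. Lata\l a and J. Zinn. Exponential and moment inequalities for $U$-statistics. In \emph{High Dimensional Probability II}, Birkh\"auser, 2000.

\bibitem{Gr} P. Grass. Microscopic derivation of Vlasov equations with singular potentials. arXiv:2105.06509.

\bibitem{HJ} M. Hauray and P.-E. Jabin. Particle approximation of Vlasov equations with singular forces: propagation of chaos. \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 48 (2015).

\bibitem{JW} P.-E. Jabin and Z. Wang. Mean field limit and propagation of chaos for Vlasov systems with bounded forces. \emph{J. Funct. Anal.} 271 (2016).

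\bibitem{JiW} N. Jiang and J. Wu. Quantitative propagation of chaos in total variation for unregularized Vlasov--Riesz--Fokker--Planck systems. arXiv:2609.23709.

\bibitem{LP} D. Lazarovici and P. Pickl. A mean field limit for the Vlasov--Poisson system. \emph{Arch. Ration. Mech. Anal.} 225 (2017).

\bibitem{MV} C. Mouhot and C. Villani. On Landau damping. \emph{Acta Math.} 207 (2011).

\bibitem{NN} P. T. Nam and T. T. Nguyen. Propagation of chaos with singular potentials: a weighted duality approach. arXiv:2611.25687.

\bibitem{PSV} G. Papanicolaou, D. Stroock and S. R. S. Varadhan. Martingale approach to some limit theorems. In \emph{Papers from the Duke Turbulence Conference}, Duke Univ., 1977.

\bibitem{RS} M. Rosenzweig and S. Serfaty. Modulated logarithmic Sobolev inequalities and generation of chaos. arXiv:2307.07587.

\bibitem{Ser} S. Serfaty, with an appendix by M. Duerinckx and S. Serfaty. Mean field limit for Coulomb-type flows. \emph{Duke Math. J.} 169 (2020).

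\end{thebibliography}

\end{document}
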